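\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[left=1.3in, right=1.3in, top=1.3in, bottom=1.3in]{geometry}
\setlist{itemsep=0pt, topsep=2pt}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Unavoidable structures of inaccessible size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finite basis theorem for tournaments can hold at an uncountable cardinal which is not weakly compact. Starting from a supercompact cardinal, we obtain a model with an inaccessible cardinal $\kappa$ and a $\kappa$-Aronszajn line $\Lambda$ such that every tournament of cardinality $\kappa$ contains the transitive tournament of type $\kappa$, $\kappa^*$ or $\Lambda$. Three is the least possible size of such a list in the absence of weak compactness.

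In the same model, the structures of cardinality $\kappa$ in any finite relational language have a finite basis, and $\kappa$ has finite Ramsey degrees in every dimension. For triples we determine the exact threshold: at an inaccessible cardinal, $\kappa\to[\kappa]^3_{20}$ implies weak compactness, but $\kappa\to[\kappa]^3_{21}$ need not.
\end{abstract}

\section{Introduction}

Given a linear order $\tau$, let $K_\tau$ be the tournament in which each edge points from the smaller vertex to the larger, and let $\tau^*$ be the reverse of $\tau$. The remaining notation is collected in Section \ref{sec:not}.

A \emph{basis} for a class of structures of cardinality $\kappa$ is a subclass such that every structure in the class contains an induced copy of one of its members. Ramsey's theorem shows that $\{K_\omega,K_{\omega^*}\}$ is a basis for the countably-infinite tournaments. Benford, DeBiasio and Larson \cite{BDL} use this fact in characterizing the oriented graphs which occur in every countably-infinite tournament, and its failure at larger cardinals is a main obstacle in their treatment of the uncountable case.

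Any basis for the tournaments of cardinality $\kappa$ includes $K_\kappa$ and $K_{\kappa^*}$, and for uncountable $\kappa$ these two suffice exactly when $\kappa$ is weakly compact. At other cardinals one tends to meet strong counterexamples. Laver (see \cite{GS}) found a tournament on $\omega_1$ with no uncountable transitive subtournament. Todorcevic \cite{T} proved $\kappa\not\to[\kappa]^2_\kappa$ whenever $\kappa$ is regular and has a non-reflecting stationary subset, and in $L$ this relation holds at every regular uncountable $\kappa$ which is not weakly compact \cite{Sho}. Kunen's model \cite{K} and its recent variant \cite{RYY}, in which $\kappa$ only just fails to be weakly compact, contain $\kappa$-Souslin trees. The question of whether square bracket relations characterize weak compactness among inaccessible cardinals goes back to Erd\H{o}s and Hajnal \cite{EH} (see also \cite{KS}). The closest positive result on bases is Moore's theorem \cite{M} that, under the Proper Forcing Axiom, the \emph{transitive} tournaments of cardinality $\aleph_1$ have a five element basis.

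Our aim is to show that a full analogue of Ramsey's theorem, valid in every dimension and with one fixed unavoidable structure, can hold without weak compactness. The integers $d_n$ below are defined in Section \ref{sec:types}; the first values are $d_2=2$, $d_3=20$ and $d_4=776$.

\begin{theorem}\label{thm:main}
Relative to a supercompact cardinal, it is consistent that there are an inaccessible cardinal $\kappa$ which is not weakly compact and a linear order $\Lambda$ of cardinality $\kappa$ such that the following hold.
\begin{enumerate}[label={(\bfseries R\arabic*)}]
\item\label{r1} Every tournament of cardinality $\kappa$ contains $K_\kappa$, $K_{\kappa^*}$ or $K_\Lambda$, and none of these three contains another.
\item\label{r2} For every finite relational language, the structures of cardinality $\kappa$ have a finite basis.
\item\label{r3} $\kappa\to[\kappa]^n_{\theta,d_n}$ for all $2\leq n<\omega$ and all $\theta<\kappa$.
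\end{enumerate}
\end{theorem}

Note that \ref{r1} also gives a three element basis for the linear orders of cardinality $\kappa$, and that \ref{r2} covers directed graphs and $n$-uniform hypergraphs and hypertournaments. Our second result, which is proved in ZFC, shows that \ref{r3} is optimal for triples.

\begin{theorem}\label{thm:20}
If $\kappa$ is inaccessible and not weakly compact, then $\kappa\not\to[\kappa]^3_{20}$.
\end{theorem}

\begin{corollary}
An inaccessible cardinal $\kappa$ is weakly compact if and only if $\kappa\to[\kappa]^3_{20}$. If a supercompact cardinal is consistent, then weak compactness does not follow from $\kappa\to[\kappa]^3_{21}$, even together with $\kappa\to[\kappa]^n_\omega$ for all $n\geq 2$.
\end{corollary}

The proof of Theorem \ref{thm:main} draws on three earlier ideas. From Kunen \cite{K} we take a generic tree whose branches restore a large cardinal. From Harrington's forcing proof of the Halpern--L\"auchli theorem, in the form Shelah \cite{She} gave it at a measurable cardinal, we take the use of many generic branches to predict colors. Our types are modeled on those of D\v{z}amonja, Larson and Mitchell \cite{DLM} for $\kappa$-dense linear orders. The arguments of \cite{She,DLM} take place in the full binary tree, where every limit stage can be passed. In an Aronszajn tree this is impossible, and the main work of the paper is an iteration which adds the required self-embeddings of such a tree without adding a branch.

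\subsection{Notation}\label{sec:not}

Throughout, $\kappa$ is a strongly inaccessible cardinal, and a set is \emph{small} if it has cardinality less than $\kappa$. We write $\kappa\to[\kappa]^n_\theta$ if every coloring of $[\kappa]^n$ with $\theta$ colors omits a color on some set of cardinality $\kappa$, and $\kappa\to[\kappa]^n_{\theta,d}$ if every such coloring takes at most $d$ colors on some set of cardinality $\kappa$.

For binary sequences $s,t$, we write $|s|$ for the length of $s$, $s\subseteq t$ if $s$ is an initial segment of $t$, and $s\wedge t$ for their \emph{meet}, that is, their longest common initial segment. For a set $T$ of sequences, $T_\alpha$ and $T_{<\alpha}$ consist of the members of length $\alpha$ and of length less than $\alpha$. Maps and restrictions act on tuples coordinatewise. A \emph{cofinal branch} of $T\subseteq 2^{<\kappa}$ is a $b\in 2^\kappa$ all of whose proper initial segments lie in $T$. In a forcing notion, $p'\leq p$ means that $p'$ is stronger.

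\section{Skew trees}

\subsection{Types and embeddings}\label{sec:types}

A \emph{skew tree} of height $\delta<\kappa$ is a non-empty set $T\subseteq 2^{\leq\delta}$, together with nodes $e_\alpha\in T_\alpha$ and relations $<_\alpha$ for $\alpha<\delta$, such that:
\begin{enumerate}[label={\bfseries A\arabic*}]
\item\label{a1} $T$ is closed under initial segments, and every node has an extension on every higher level.
\item\label{a2} $T_{\alpha+1}=\{t\cat0:t\in T_\alpha\}\cup\{e_\alpha\cat1\}$.
\item\label{a3} $<_\alpha$ well-orders $T_\alpha\setminus\{e_\alpha\}$, and $u<_\alpha v$ whenever $|u\wedge e_\alpha|<|v\wedge e_\alpha|$.
\end{enumerate}
A skew tree of height $\kappa$ is a subset of $2^{<\kappa}$ with the same structure for all $\alpha<\kappa$. We call the nodes $e_\alpha$ \emph{forks}. The meet of two incomparable nodes is always a fork.

Let $\varepsilon\in\{0,1\}$. A map $f:T_{<\gamma}\to T$ is an \emph{$\varepsilon$-embedding} if there is a strictly increasing map $h$ from $\gamma$ to the height of $T$, called the \emph{level map}, such that:
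\begin{enumerate}[label={\bfseries B\arabic*}]
\item\label{b1} $f$ maps $T_\alpha$ injectively into $T_{h(\alpha)}$, sends $e_\alpha$ to $e_{h(\alpha)}$, and carries $<_\alpha$ into $<_{h(\alpha)}$.
\item\label{b2} If $\alpha<|t|$, then $f(t\rs\alpha)\subseteq f(t)$. If in addition $t\rs\alpha=e_\alpha$, then $f(t)(h(\alpha))\equiv t(\alpha)+\varepsilon \pmod 2$.
\end{enumerate}
Such a map preserves meets. It preserves the lexicographic order of incomparable nodes if $\varepsilon=0$, and reverses it if $\varepsilon=1$. When $T$ has height $\kappa$, an \emph{embedding} is a $0$-embedding defined on all of $T$. A composition of embeddings is an embedding.

A finite non-empty set $B$ of forks is \emph{closed} if it is closed under meets. List it as $b_0,\dots,b_{m-1}$ with lengths $\alpha_0<\dots<\alpha_{m-1}$. The \emph{type} of $B$ records $m$, the digits $b_j(\alpha_i)$ for $i<j$, and, for $j,l\geq i$, whether $b_j\rs\alpha_i=b_l\rs\alpha_i$ and whether $b_j\rs\alpha_i<_{\alpha_i}b_l\rs\alpha_i$. There are finitely many types of each size, and embeddings preserve closed sets and their types.

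The type of a finite antichain of forks is the type of its closure under meets. To count these types, define a \emph{pattern} of order $n$ to consist of
\begin{itemize}
\item a rooted tree with $n$ leaves in which every other vertex has a left and a right child,
\item a linear order of its $2n-1$ vertices in which parents precede their children, and
\item for each vertex $v$, a linear order of the edges which \emph{pass} $v$, meaning that the parent precedes $v$ and the child follows $v$. We require that an edge whose child has an earlier meet with $v$ comes first.
\end{itemize}
Let $d_n$ be the number of patterns of order $n$, up to isomorphism. In the closure $B$ of an antichain, the edges passing $b_i$ correspond to the distinct nodes $b_j\rs\alpha_i\neq b_i$ with $j>i$. So by \ref{a3}, antichains of size $n$ have at most $d_n$ types.

For $n=2$ the only information is whether the earlier leaf is on the left, so $d_2=2$. For $n=3$ there are two trees, each with eight orders of its vertices. The passing edges leave a choice only when the leaf adjacent to the root comes after the other internal vertex and before the other two leaves. This happens in four of the sixteen cases, so $d_3=20$.

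\subsection{Stabilizing trees have the Ramsey property}

Let $T$ be a skew tree of height $\kappa$ and let $1\leq m<\omega$. An \emph{$m$-coloring} of $T$ is a function $F$, with values in some $\theta<\kappa$, defined on all triples $(\sigma,\alpha,\bar u)$ where $\sigma\in T^{<\omega}$, $\alpha<\kappa$, and $\bar u$ is a tuple from $T_\alpha$ of length at most $m$.

We say that $T$ is \emph{stabilizing} if for every $m$ and every $m$-coloring $F$ there is an embedding $f$, with level map $h$, having the following property. Suppose $\beta\leq\alpha<\kappa$, $\sigma\in(T_{<\beta})^{<\omega}$, $\bar u$ is a $<_\alpha$-increasing tuple from $T_\alpha\setminus\{e_\alpha\}$ of length at most $m$, and the tuple $(e_\alpha,\bar u)\rs\beta$ is injective. Then
\[F(f\sigma,h(\alpha),f\bar u)\ \text{ depends only on $\sigma$ and $(e_\alpha,\bar u)\rs\beta$.}\]

\begin{lemma}\label{lem:ramsey}
Let $T$ be stabilizing, let $m<\omega$, and let $c$ color the closed sets of size at most $m$ with fewer than $\kappa$ colors. Then there is an embedding $f$ such that $c(f[B])$ depends only on the type of $B$.
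\end{lemma}

\begin{proof}
Since embeddings preserve types, we may treat the sizes one at a time, so consider only sets of size $m$. For such a set $B$, listed as above, let $\beta_0=0$ and $\beta_i=\alpha_{i-1}+1$ for $1\leq i\leq m$. The \emph{$i$-th stem} of $B$ is
\[(b_0,\dots,b_{i-1},\,b_i\rs\beta_i,\dots,b_{m-1}\rs\beta_i).\]
Call $c$ \emph{$i$-simple} if $c(B)$ depends only on the type and the $i$-th stem of $B$. Every coloring is $m$-simple, and a $0$-simple coloring depends only on the type. So it is enough to show that if $c$ is $(i+1)$-simple, then $B\mapsto c(f[B])$ is $i$-simple for some embedding $f$.

Let $\sigma(B)=(b_0,\dots,b_{i-1})$, and let $\bar u(B)$ list in $<_{\alpha_i}$-increasing order the nodes $b_j\rs\alpha_i$, $j>i$, which differ from $b_i$. The $(i+1)$-th stem can be recovered from the type, $\sigma(B)$, $\alpha_i$ and $\bar u(B)$. Hence there is an $m$-coloring $F$, whose colors code functions from types to colors of $c$, such that $F(\sigma(B),\alpha_i,\bar u(B))$ takes the value $c(B)$ at the type of $B$. Let $f$ be the embedding given for $F$ by the definition of a stabilizing tree. Then $c(f[B])$ is determined by the type of $B$ and $F(f\sigma(B),h(\alpha_i),f\bar u(B))$.

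The meet of two distinct entries of $(b_i,\bar u(B))$ is a member of $B$ of length less than $\alpha_i$, and so of length less than $\beta_i$. Thus $(b_i,\bar u(B))\rs\beta_i$ is injective. It follows that $c(f[B])$ depends only on the type, $\sigma(B)$ and $(b_i,\bar u(B))\rs\beta_i$, all of which can be read from the type and the $i$-th stem.
\end{proof}

\subsection{Obtaining the bases}

In this section we deduce Theorem \ref{thm:main} from the following result, which is proved in Section \ref{sec:force}.

\begin{theorem}\label{thm:tree}
If $\kappa$ is supercompact, then there is a forcing extension in which $\kappa$ is inaccessible and there is a stabilizing skew tree $T$ of height $\kappa$ which has no cofinal branch and admits a $1$-embedding $\rho:T\to T$.
\end{theorem}

Fix such $T$ and $\rho$. Since $T$ has small levels and no cofinal branch, $\kappa$ is not weakly compact. Also, by \ref{a1}, every node lies below a fork.

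\begin{lemma}\label{lem:X}
There is an antichain $X$ of $\kappa$ many forks, together with a map $X\to X$ which reverses the lexicographic order.
\end{lemma}

\begin{proof}
For a fork $e$, let $e^+$ be the shortest fork extending $e\cat0$. Every fork extending $e\cat0$ extends $e^+$. All sets $\{e,e'\}$ of forks with $e\cat0\subseteq e'$ have the same type. Color them according to whether $e'=e^+$, and let $f$ be given by Lemma \ref{lem:ramsey}. Since $f(e^{++})\neq f(e)^+$, homogeneity gives $f(e^+)\neq f(e)^+$, and so $f(e)^+\subsetneq f(e^+)$ for every $e$. Let $w(e)$ be the immediate successor of $f(e)^+$ which is not below $f(e^+)$.

If $e'$ is a fork and $f(e')\supseteq w(e)$, then $e'\supseteq e\cat0$ and so $f(e')\supseteq f(e^+)$, which is impossible. Consequently $w(e)\subsetneq w(e')$ is impossible too, as it would give $w(e)\subseteq f(e')^+\subseteq f(e'^+)$. Finally, $w(e)$ determines $f(e)^+$, and hence $f(e)$, which is the last fork properly below $f(e)^+$. So the nodes $w(e)$ are pairwise incomparable.

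Choose a fork $g(e)\supseteq w(e)$ for each $e$, and let $X$ be the range of $g$. As $g(e)\supseteq f(e)$, the map $g$ preserves the lexicographic order of incomparable forks. So $g\circ\rho$ reverses the order on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be as in Lemma \ref{lem:X}, let $\Lambda$ be $X$ with the lexicographic order, and identify $\kappa$ with the set of forks. An antichain is the set of maximal elements of its closure. So by Lemma \ref{lem:ramsey}, for every coloring $c$ of the sets of at most $n$ forks with fewer than $\kappa$ colors, there is an embedding $f$ such that $c(f[a])$ depends only on the type of $a$, for all non-empty $a\subseteq X$ with $|a|\leq n$. This proves \ref{r3}.

For \ref{r2}, let $n$ bound the arities of the relations. Given a structure on the set of forks, color a finite set by the isomorphism type of the substructure it induces, with its elements listed by length. The structure pulled back to $X$ by $f$ is then determined by a function from a fixed finite set of types to a fixed finite set of colors. Only finitely many structures arise in this way.

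For a tournament, only the two types of pairs matter. So the pulled back tournament orders $X$ by length, lexicographically, or by the reverse of one of these. We obtain $K_\kappa$, $K_\Lambda$, $K_{\kappa^*}$ or $K_{\Lambda^*}$, and the last contains $K_\Lambda$ by Lemma \ref{lem:X}. Finally, $\Lambda$ has no strictly monotone sequence of length $\kappa$: the restrictions of such a sequence to each level would be eventually constant, giving a cofinal branch. Hence none of $K_\kappa$, $K_{\kappa^*}$, $K_\Lambda$ contains another, and \ref{r1} holds.
\end{proof}

\subsection{Twenty colors are needed for triples}

\begin{proof}[Proof of Theorem \ref{thm:20}]
As $\kappa$ is not weakly compact, there is a set $R\subseteq2^{<\kappa}$, closed under initial segments, with nodes of every length and no cofinal branch. Choose $x_\alpha\in R_\alpha$ for each $\alpha$, and well-order each level of $R$. Suppose $x_\alpha,x_\beta,x_\gamma$ form an antichain whose closure has five different lengths. This closure determines a pattern: order the edges passing a vertex $v$ by their meets with $v$, and break ties using the well-order of $R_{|v|}$. Color $\{\alpha,\beta,\gamma\}$ by that pattern, and give the remaining triples any of the twenty colors.

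Let $Y\subseteq\kappa$ have cardinality $\kappa$, and let $S$ be the set of nodes lying below $x_\alpha$ for $\kappa$ many $\alpha\in Y$. Each node of $S$ has extensions in $S$ on all higher levels. Since there is no cofinal branch, it also has arbitrarily long extensions whose two immediate successors both lie in $S$.

To realize a pattern in $Y$, go through its vertices in order, keeping one node of $S$ for each edge whose parent has been placed and whose child has not. Place each vertex above the node kept for it, at a level higher than all those used so far. Use a splitting node of $S$ for an internal vertex, and some $x_\alpha$ with $\alpha\in Y$ for a leaf. This realizes every pattern in which there is no tie to break.

In the remaining patterns, the root has one successor $s\in S$ leading to two leaves and another successor $w\in S$ leading to the third. The third leaf must come after the split above $s$ and before the other two leaves, and the order of the two edges passing it is prescribed. By repeated splitting, find two infinite sequences of pairwise incomparable nodes of $S$ above $s$, one lexicographically increasing and one decreasing. Choose $\alpha\in Y$ greater than all their lengths with $w\subseteq x_\alpha$, and extend them all within $S$ to level $\alpha$. The well-order of $R_\alpha$ increases somewhere along each sequence. So there are a pair on which it agrees with the lexicographic order and a pair on which it disagrees. Take the appropriate pair, and place the last two leaves above it in the required order.
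\end{proof}

\begin{question}
Let $n\geq4$. Does $\kappa\to[\kappa]^n_{d_n}$ imply that an inaccessible cardinal $\kappa$ is weakly compact?
\end{question}

\section{Forcing a stabilizing tree}\label{sec:force}

In this section we prove Theorem \ref{thm:tree}. By Laver \cite{L}, we may assume that $\kappa$ remains supercompact after any ${<}\kappa$-directed closed forcing. Forcing once more with such a poset, we may also assume $2^\kappa=\kappa^+$.

We add $T$ together with $\kappa^+$ many embeddings, one for each coloring. The iteration is not closed, but it becomes closed once enough branches are added to $T$. The large cardinal recovered in this way provides, at each stage, a device for predicting colors, which we describe first.

Let $T$ be a skew tree of height $\kappa$. For a set $J$, let $Q(J)$ be the set of partial functions $q$ from $J$ to $T$ with small domain, where $q'\leq q$ if $q'(j)\supseteq q(j)$ for all $j\in\dom q$. Given $m$ and a linearly ordered set $Y$, let $J(Y)$ be the disjoint union
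\[J(Y)=\{*\}\cup Y\cup(\kappa\times[Y]^{\leq m}).\]
For $a\in[Y]^l$ with $l\leq m$, the increasing enumeration of $a$ induces a bijection $J(l)\to J(a)$. For $q\in Q(J(Y))$, let $q^a\in Q(J(l))$ be the pullback of $q\rs J(a)$ under this bijection.

A \emph{predictor} for an $m$-coloring $F$ is a family of partial functions $P^l_\sigma$ from $Q(J(l))$ to the ordinals, for $\sigma\in T^{<\omega}$ and $l\leq m$, with the following properties. (We omit the superscript $l$.)
\begin{enumerate}[label={\bfseries C\arabic*}]
\item\label{c1} The domain of $P_\sigma$ is dense and open, and $P_\sigma(q')=P_\sigma(q)$ whenever $q'\leq q\in\dom P_\sigma$.
\item\label{c2} Let $Y$ be a small well-ordered set, let $q\in Q(J(Y))$ be defined on all of $\{*\}\cup Y$, and let $\Sigma\subseteq T^{<\omega}$ be small. Then there are arbitrarily large $\alpha<\kappa$ with $e_\alpha\supseteq q(*)$ for which there exist distinct $u_y\in T_\alpha\setminus\{e_\alpha\}$ with $u_y\supseteq q(y)$, for $y\in Y$, such that
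\begin{enumerate}[label=(\roman*)]
\item $u_y<_\alpha u_{y'}$ whenever $y<y'$ and $u_y\wedge e_\alpha=u_{y'}\wedge e_\alpha$, and
\item $F(\sigma,\alpha,(u_y)_{y\in a})=P_\sigma(q^a)$ for all $\sigma\in\Sigma$ and $a\in[Y]^{\leq m}$ for which the right-hand side is defined.
\end{enumerate}
\end{enumerate}

\subsection{The iteration}

We define $\PP_i$ for $i\leq\kappa^+$ by recursion. Along the way we choose, for each $k<\kappa^+$, an integer $m_k\geq1$ and $\PP_k$-names $\dot F_k$ and $\dot P_k$ for an $m_k$-coloring of the generic tree and a predictor for it. Lemma \ref{lem:pred} will show that $\dot P_k$ can be chosen, using only the choices made below $k$. Let $\varepsilon_0=1$ and $\varepsilon_k=0$ for $k>0$.

A condition $p\in\PP_i$ consists of a skew tree $T^p$ of height $\delta^p<\kappa$, a small set $\supp(p)\subseteq i$, and for each $k\in\supp(p)$ a quadruple $(\gamma,f,\ell,v)=(\gamma^p_k,f^p_k,\ell^p_k,v^p_k)$ satisfying \ref{d1}--\ref{d4} below. We write $p\rs k$ for the result of discarding the coordinates $\geq k$. In discussing coordinate $k$, we write $\mathcal T_\beta$ for the set of non-empty injective tuples from level $\beta$ of length at most $m_k+1$.
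\begin{enumerate}[label={\bfseries D\arabic*}]
\item\label{d1} $\gamma\leq\delta^p$, and $f:T^p_{<\gamma}\to T^p$ is an $\varepsilon_k$-embedding, with level map $h$.
\item\label{d2} $\ell$ is a partial function with small domain from $\mathcal T_\gamma\times\kappa$ to the top level of $T^p$. For each $t\in T^p_\gamma$, the node $\pi(t):=\ell((t),0)$ is defined, and \ref{b2} holds for $t$ with $\pi(t)$ in place of $f(t)$.
\item\label{d3} $v$ assigns an ordinal below $\kappa$ to each pair $(\sigma,\bar t)$ such that $\bar t\in\mathcal T_\beta$ and $\sigma\in(T^p_{<\beta})^{<\omega}$ for some $\beta\leq\gamma$. Moreover, $v(\sigma,\bar t)=v(\sigma,\bar t\rs\beta')$ whenever the right-hand side is defined.
\end{enumerate}
We call the values of $\ell$ \emph{pointers}. For $\bar t=(t,u_0,\dots,u_{l-1})\in\mathcal T_\gamma$, define a partial function $q_{\bar t}$ on $J(l)$ by
\[q_{\bar t}(*)=\pi(t),\qquad q_{\bar t}(j)=\pi(u_j),\qquad q_{\bar t}(\iota,s)=\ell\big((t,(u_j)_{j\in s}),1+\iota\big).\]
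Note that distinct elements of $J(l)$ refer to distinct arguments of $\ell$.
\begin{enumerate}[label={\bfseries D\arabic*},start=4]
\item\label{d4} $p\rs k$ belongs to $\PP_k$ and forces the following.
\begin{enumerate}[label=(\roman*)]
\item $(\dot P_k)_{f\sigma}(q_{\bar t})=v(\sigma,\bar t)$ for all $\bar t\in\mathcal T_\gamma$ and $\sigma\in(T^p_{<\gamma})^{<\omega}$.
\item $\dot F_k(f\sigma,h(\alpha),f\bar u)=v(\sigma,(e_\alpha,\bar u))$ for all $\alpha<\gamma$, all $\sigma\in(T^p_{<\alpha})^{<\omega}$, and all $<_\alpha$-increasing $\bar u$ with $(e_\alpha,\bar u)\in\mathcal T_\alpha$.
\end{enumerate}
\end{enumerate}
We put $p'\leq p$ if $T^{p'}$ end-extends $T^p$ (keeping its forks and well-orders), $\supp(p')\supseteq\supp(p)$, and for each $k\in\supp(p)$ we have $\gamma^{p'}_k\geq\gamma^p_k$, $f^{p'}_k\supseteq f^p_k$, $v^{p'}_k\supseteq v^p_k$, and
\[\ell^{p'}_k(\bar t,\iota)\supseteq\ell^p_k(\bar t\rs\gamma^p_k,\iota)\]
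for all $\bar t\in\mathcal T_{\gamma^{p'}_k}$ and $\iota<\kappa$ for which the right-hand side is defined. (In particular, the left-hand side is then defined.) Let $\PP=\PP_{\kappa^+}$.

\begin{lemma}\label{lem:raise}
Let $p\in\PP_i$, let $k\leq i$, and let $p_1\leq p\rs k$ in $\PP_k$. Add to $p_1$ the coordinates $\geq k$ of $p$, replacing each of their pointers by an arbitrary extension on the top level of $T^{p_1}$. The result is a condition extending both $p$ and $p_1$.
\end{lemma}

\begin{proof}
Call the result $p'$, and check by induction on $j$ that $p'\rs j$ is a condition extending $p\rs j$. Extending the pointers preserves \ref{d2}, and it preserves \ref{d4} by \ref{c1}.
\end{proof}

Thus $\PP_k$ is a complete suborder of $\PP_i$. Taking $k=0$, we see that we can always add one level to a condition, with any fork and any well-order allowed by \ref{a3}, and with the pointers extended in any way.

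\begin{lemma}\label{lem:cc}
$|\PP_k|\leq\kappa$ for $k<\kappa^+$, and $\PP$ has the $\kappa^+$-chain condition.
\end{lemma}

\begin{proof}
The first statement follows from $\kappa^{<\kappa}=\kappa$. Let $p_\xi\in\PP$ for $\xi<\kappa^+$. If $\xi$ has cofinality $\kappa$, then $p_\xi\rs\xi\in\PP_k$ for some $k<\xi$. By Fodor's lemma there are $\xi<\xi'$ with $p_\xi\rs\xi=p_{\xi'}\rs\xi'$ and $p_\xi\in\PP_{\xi'}$. These two conditions are compatible by Lemma \ref{lem:raise}.
\end{proof}

\subsection{Adding branches makes the iteration closed}

Let $\mathcal D\subseteq\PP_i$ be small, non-empty and directed. Put $\delta=\sup_{p\in\mathcal D}\delta^p$ and $T^*=\bigcup_{p\in\mathcal D}T^p$, and for $k$ in the union of the supports put $\gamma_k=\sup_p\gamma^p_k$. A \emph{limit node} is a $z\in2^\delta$ with $z\rs\delta^p\in T^p$ for all $p\in\mathcal D$.

Suppose $Z$ is a set of limit nodes such that every node of $T^*$ has an extension in $Z$. Then $T^*\cup Z$ is a skew tree of height $\delta$. For a tuple $\bar t\in\mathcal T_{\gamma_k}$ from this tree, let
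\[\ell_k(\bar t,\iota)=\bigcup_{p\in\mathcal D}\ell^p_k(\bar t\rs\gamma^p_k,\iota),\]
where the union is over the defined terms, provided there is at least one. By directedness this is a limit node. We say that $Z$ is \emph{admissible} if it contains all of the nodes $\ell_k(\bar t,\iota)$.

\begin{lemma}\label{lem:limit}
If $Z$ is admissible, then $\mathcal D$ has a lower bound whose tree is $T^*\cup Z$.
\end{lemma}

\begin{proof}
At coordinate $k$ use $\gamma_k$, $\ell_k$, and the unions of the maps $f^p_k$ and $v^p_k$. If $\bar t\in\mathcal T_{\gamma_k}$ and $\sigma$ is a finite sequence of nodes of length less than $\gamma_k$, then there is $p\in\mathcal D$ such that $v^p_k(\sigma,\bar t\rs\gamma^p_k)$ is defined. By \ref{d3} its value does not depend on $p$, and we take it as $v(\sigma,\bar t)$. Now \ref{d1}--\ref{d3} are immediate, and we verify \ref{d4} by induction on $k$. For $p$ as above, $q_{\bar t}$ extends the function $q_{\bar t\rs\gamma^p_k}$ computed in $p$, so (i) follows from \ref{c1}. Each instance of (ii) is an instance of (ii) for some member of $\mathcal D$.
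\end{proof}

For a ground model set $J$ with $|J|\geq\kappa$, let $\A_i(J)$ consist of the pairs $(p,q)$ where $p\in\PP_i$ and $q$ is a partial function with small domain from $J$ \emph{onto} the top level of $T^p$. Both coordinates are ordered by extension. If $(p,q)\in\A_i(J)$ and $p'\leq p$, then $(p',q')\leq(p,q)$ for some $q'$: extend each value of $q$ to the new top level, and use new indices to cover the rest of that level. We will often do this without comment.

\begin{lemma}\label{lem:closed}
$\A_i(J)$ is ${<}\kappa$-directed closed. If $G_i$ is $\PP_i$-generic, then $V[G_i]$ has no new sequences of ordinals of length less than $\kappa$, and $T=\bigcup_{p\in G_i}T^p$ is a skew tree of height $\kappa$. Moreover, the following hold in $V[G_i]$.
\begin{enumerate}[label=(\roman*)]
\item $Q(J)$ adds no sequences of ordinals of length less than $\kappa$, and forces that $\kappa$ is supercompact.
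\item The intersection of fewer than $\kappa$ dense open subsets of $Q(J)$ is dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a small directed set of pairs $(p,q)$, let $Z$ be the set of all limit nodes for its first coordinates. For each index $j$ which is used, the union of the nodes $q(j)$ is a limit node. Since the maps $q$ are onto, every node of $T^*$ lies below one of these unions. So $Z$ is admissible, and Lemma \ref{lem:limit} gives a lower bound $p^*$ for the first coordinates. As $Z$ is small, we can extend the map given by the unions to a map $q^*$ onto $Z$. Then $(p^*,q^*)$ is a lower bound.

By the remark before the lemma, $(p,q)\mapsto p$ is a projection, so $\PP_i$ adds no short sequences. Adding levels one at a time and using closure shows that the heights are unbounded in $\kappa$. It follows that $(p,q)\mapsto(p,\check q)$ embeds $\A_i(J)$ densely into $\PP_i*\dot Q(J)$, which gives (i).

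For (ii), let $q\in Q(J)$ and let $D_\xi$ ($\xi<\mu<\kappa$) be dense and open. Take a generic filter containing $q$, and let $b_j$ ($j\in J$) be the cofinal branches it adds. Pick $q_\xi\in D_\xi$ in the filter. Let $a$ be the union of the domains of $q$ and the $q_\xi$, and let $\eta<\kappa$ bound the lengths of their values. By (i), $(b_j\rs\eta)_{j\in a}$ is a condition. It extends $q$ and belongs to every $D_\xi$.
\end{proof}

\subsection{Every coloring has a predictor}

\begin{lemma}\label{lem:pred}
If $G_i$ is $\PP_i$-generic, then in $V[G_i]$ every $m$-coloring $F$ of $T$ has a predictor.
\end{lemma}

\begin{proof}
Work in $V[G_i]$. By the Erd\H{o}s--Rado theorem, fix $\lambda$ with $\lambda\to(\kappa)^{2m}_{2^\kappa}$. Let $Q=Q(\{*\}\cup\lambda)$, and let $b_*$ and $b_\xi$ ($\xi<\lambda$) be the generic branches.

\medskip\noindent\emph{Choosing an ultrafilter.} For a small set $a\subseteq\lambda$, let $Z_a$ be the set of $\alpha<\kappa$ such that
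\begin{itemize}
\item $e_\alpha=b_*\rs\alpha$, and the nodes $b_\xi\rs\alpha$ ($\xi\in a$) are distinct elements of $T_\alpha\setminus\{e_\alpha\}$, and
\item $b_\xi\rs\alpha<_\alpha b_{\xi'}\rs\alpha$ whenever $\xi<\xi'$ in $a$ and these two nodes have the same meet with $e_\alpha$.
\end{itemize}
We claim that $Z_a$ is unbounded. We argue by density in $\A_i(\{*\}\cup\lambda)$. Two indices with the same value can be separated by adding a level whose fork is that value. So by closure, any condition extends to some $(p,q)$ with $\delta^p$ as large as we like and with $q$ defined and injective on $\{*\}\cup a$. Now add a level with fork $q(*)$, and with a well-order which breaks the ties in \ref{a3} among the nodes $q(\xi)$, $\xi\in a$, according to their indices. This forces $\delta^p\in Z_a$.

Since $Z_a$ decreases as $a$ grows, these sets and the final segments of $\kappa$ generate a $\kappa$-complete filter. By Lemma \ref{lem:closed}, $\kappa$ is strongly compact after forcing with $Q$, so the filter extends to a $\kappa$-complete ultrafilter $U$ there. Fix a name for $U$. For $\sigma\in T^{<\omega}$ and $a\in[\lambda]^{\leq m}$, let $\dot c_\sigma(a)$ name the value which
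\[F\big(\sigma,\alpha,(b_\xi\rs\alpha)_{\xi\in a}\big)\]
takes for $U$-almost all $\alpha$.

\medskip\noindent\emph{Making the names uniform.} As $|T|=\kappa=\kappa^{<\kappa}$, the poset $Q$ has the $\kappa^+$-chain condition. So for each $a\in[\lambda]^{\leq m}$ there is a set $W_a\supseteq\{*\}\cup a$ of $\kappa$ many coordinates such that, for all $q$, $\sigma$ and $\zeta$, the condition $q$ forces $\dot c_\sigma(a)=\zeta$ if and only if $q\rs W_a$ does. Enumerate $W_a$ injectively as $(w_\nu(a))_{\nu<\kappa}$, beginning with $*$ and then the elements of $a$ in increasing order. By the choice of $\lambda$, there is $I\subseteq\lambda$ of order type $\kappa$ such that for all $a,a'\in[I]^{\leq m}$:
\begin{enumerate}[label=(\alph*)]
\item whether $w_\nu(a)=w_{\nu'}(a')$ depends only on $\nu$, $\nu'$ and the order type of $(a\cup a';<,a,a')$, and
\item if $|a|=|a'|$, then the bijection $w_\nu(a)\mapsto w_\nu(a')$ carries the conditions on $W_a$ which force $\dot c_\sigma(a)=\zeta$ exactly to the conditions on $W_{a'}$ which force $\dot c_\sigma(a')=\zeta$, for all $\sigma$ and $\zeta$.
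\end{enumerate}

To put (a) in a usable form, we transfer it to the rationals. For $x,x'\in[\QQ]^{\leq m}$, write $(\nu,x)\sim(\nu',x')$ if $w_\nu(a)=w_{\nu'}(a')$ for some, and hence all, $a,a'\subseteq I$ in the same relative position as $x,x'$. This is an equivalence relation, because any finite subset of $\QQ$ has an order-isomorphic copy in $I$. The group of order automorphisms of $\QQ$ acts on its classes, with at most $\kappa$ orbits.

Say that a finite $s\subseteq\QQ$ \emph{supports} a class if every automorphism fixing $s$ pointwise fixes the class. The class of $(\nu,x)$ is supported by $x$. The intersection of two supports is a support (this is the basic fact about the ordered Mostowski model, see \cite[Section 4.5]{J}), so every class has a least support. A class is determined by its orbit and its least support, since an automorphism which preserves a finite set fixes it pointwise.

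Returning to $I$, we conclude that each coordinate $w_\nu(a)$ determines, and is determined by, an orbit together with a subset $s$ of $a$. The orbit and the position of $s$ in $a$ depend only on $\nu$ and $|a|$. The coordinate $*$ forms one orbit, with $s=\emptyset$, and the coordinates $\xi\in I$ form another, with $s=\{\xi\}$. Number the other orbits by ordinals $\iota<\kappa$, and rename the corresponding coordinates $(\iota,s)$. Assign unused coordinates to the remaining elements of $\kappa\times[I]^{\leq m}$. Now $J(I)$ is a set of coordinates of $Q$ and $W_a\subseteq J(a)$. Moreover, when $|a|=|a'|$, the bijection $J(a)\to J(a')$ induced by the increasing map $a\to a'$ sends $w_\nu(a)$ to $w_\nu(a')$.

\medskip\noindent\emph{Defining the predictor.} For $q\in Q(J(l))$, let $P_\sigma(q)=\zeta$ if the copy of $q$ on $J(a)$ forces $\dot c_\sigma(a)=\zeta$, where $a\in[I]^l$. By (b) this does not depend on $a$, and \ref{c1} holds by the choice of $W_a$.

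For \ref{c2}, we may assume $Y\subseteq I$, so that $q\in Q$. Force with $Q$ below $q$. Then $\dot c_\sigma(a)$ is interpreted as $P_\sigma(q^a)$ whenever the latter is defined. By $\kappa$-completeness, $U$-almost every $\alpha\in Z_Y$ satisfies the conclusion of \ref{c2} with $u_y=b_y\rs\alpha$. For each such $\alpha$ the sequence $(u_y)_{y\in Y}$ belongs to $V[G_i]$, so the conclusion holds there.
\end{proof}

This completes the recursive definition, apart from the choice of the colorings. By Lemma \ref{lem:cc}, every $m$-coloring in $V^\PP$ has a $\PP_k$-name for some $k<\kappa^+$. Since $2^\kappa=\kappa^+$, the usual bookkeeping lets us arrange that each one is the interpretation of $\dot F_k$ for some $k>0$ with $m_k=m$.

\subsection{The embeddings are total}

\begin{lemma}\label{lem:extend}
For all $p\in\PP$, $k<\kappa^+$ and $\eta<\kappa$, there is $p'\leq p$ with $k\in\supp(p')$ and $\gamma^{p'}_k\geq\eta$.
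\end{lemma}

\begin{proof}
It is enough to show that we can put $k$ into the support, and that we can increase $\gamma^p_k$ by one, since we can then iterate in the closed poset $\A_{\kappa^+}(\kappa)$. By Lemma \ref{lem:raise}, we need only find a suitable extension of $p\rs(k+1)$ in $\PP_{k+1}$.

Let $G_k$ be generic with $p\rs k\in G_k$, and let $F$ and $P$ be the interpretations of $\dot F_k$ and $\dot P_k$. We construct the new $k$-th coordinate in $V[G_k]$, allowing the pointers to be arbitrary nodes of $T$. The data constructed will lie in $V$. We then take $p_1\leq p\rs k$ in $G_k$ which forces the required statements and whose height exceeds the lengths of all nodes involved, and we extend the pointers to the top level of $T^{p_1}$. By \ref{c1}, this gives a condition.

If $k\notin\supp(p)$, take $\gamma=0$. The only tuple in $\mathcal T_0$ is $\bar t=(\emptyset)$. By \ref{c1} we can choose $\ell$ so that $\pi(\emptyset)$ and $P_\emptyset(q_{\bar t})$ are defined, and we let $v(\emptyset,\bar t)$ be the latter value.

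Now suppose the $k$-th coordinate of $p$ is $(\gamma,f,\ell,v)$. Let $Y=T_\gamma\setminus\{e_\gamma\}$, ordered by $<_\gamma$. Define $q\in Q(J(Y))$ by
\[q(*)=\pi(e_\gamma),\qquad q(y)=\pi(y),\qquad q(\iota,a)=\ell((e_\gamma,\bar a),1+\iota),\]
where $\bar a$ is the increasing enumeration of $a$. Then $q^a=q_{(e_\gamma,\bar a)}$. Apply \ref{c2} with $\Sigma=\{f\sigma:\sigma\in(T_{<\gamma})^{<\omega}\}$ to obtain $\alpha>\delta^p$ and nodes $u_y$. Extend $f$ by setting $h(\gamma)=\alpha$, $f(e_\gamma)=e_\alpha$ and $f(y)=u_y$.

Property \ref{b2} holds on level $\gamma$ because $f(t)\supseteq\pi(t)$. It gives $u_y\wedge e_\alpha=f(y\wedge e_\gamma)$ for all $y\in Y$. If $y<_\gamma y'$, then $|y\wedge e_\gamma|\leq|y'\wedge e_\gamma|$. So $u_y<_\alpha u_{y'}$, by \ref{a3} if the inequality is strict and by \ref{c2}(i) otherwise. Thus \ref{b1} holds. Also, \ref{c2}(ii) and \ref{d4}(i) for $p$ together give \ref{d4}(ii) on level $\gamma$.

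It remains to define the new pointers, which we regard as a condition $r\in Q(\mathcal T_{\gamma+1}\times\kappa)$. Begin with
\[r((y\cat0),0)=u_y\cat0,\qquad r((e_\gamma\cat j),0)=e_\alpha\cat(j+\varepsilon_k\bmod 2)\]
for $y\in Y$ and $j\in\{0,1\}$. At all other arguments, put $r(\bar t,\iota)=\ell(\bar t\rs\gamma,\iota)$ whenever this is defined. For each $\bar t\in\mathcal T_{\gamma+1}$ and $\sigma\in(T_{<\gamma+1})^{<\omega}$, the set of pointer assignments for which $P_{f\sigma}(q_{\bar t})$ is defined is dense and open, by \ref{c1}. By Lemma \ref{lem:closed}(ii), we can extend $r$ into all of these sets. Put $v(\sigma,\bar t)=P_{f\sigma}(q_{\bar t})$.

If $v(\sigma,\bar t\rs\beta)$ is defined for some $\beta\leq\gamma$, then so is $v(\sigma,\bar t\rs\gamma)$, and $q_{\bar t}$ extends the old $q_{\bar t\rs\gamma}$. Hence $v(\sigma,\bar t)=v(\sigma,\bar t\rs\gamma)=v(\sigma,\bar t\rs\beta)$, and \ref{d3} holds as well.
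\end{proof}

\subsection{The tree has no cofinal branch}

To keep a given limit node out of the tree, we have to make sure that no pointer converges to it. Since pointers can be composed, we keep track of them by \emph{terms}. Write $\A=\A_{\kappa^+}(\kappa)$.

Every $j<\kappa$ is a term, with value $q(j)$ at $(p,q)\in\A$. If $\tau_0,\dots,\tau_l$ are terms, $k<\kappa^+$ and $\iota<\kappa$, then $\langle k,\iota,\tau_0,\dots,\tau_l\rangle$ is a term. Its value at $(p,q)$ is $\ell^p_k(\bar z\rs\gamma^p_k,\iota)$, where $\bar z$ is the tuple of values of $\tau_0,\dots,\tau_l$. Values may be undefined, and only a small set of terms is defined at any one condition. A defined value lies on the top level, and when the condition is strengthened it remains defined and is extended.

\begin{lemma}\label{lem:terms}
If $\tau$ is defined at $(p,q)\in\A$, then there are $(p',q'),(p',q'')\leq(p,q)$, with the same first coordinate, at which $\tau$ has different values.
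\end{lemma}

\begin{proof}
We use induction on $\tau$. If $\tau=j$, add a level with fork $q(j)$, and let $q'(j)$ and $q''(j)$ be its two successors.

Let $\tau=\langle k,\iota,\tau_0,\dots,\tau_l\rangle$. Choose $(p',q'),(p',q'')\leq(p,q)$ at which $\tau_0$ has different values. By Lemma \ref{lem:extend}, we can extend $p'$, and with it $q'$ and $q''$, so that these values already differ below level $\gamma^{p'}_k$. The two values of $\tau$ are then $\ell^{p'}_k(\bar t',\iota)$ and $\ell^{p'}_k(\bar t'',\iota)$ for two different tuples $\bar t'$ and $\bar t''$. If they are the same node $w$, add a level with fork $w$. By Lemma \ref{lem:raise}, we may extend the first of these pointers to $w\cat0$ and the second to $w\cat1$.
\end{proof}

\begin{lemma}\label{lem:nobranch}
$\PP$ forces that $T$ has no cofinal branch.
\end{lemma}

\begin{proof}
Suppose $p_0$ forces that $\dot b$ is a cofinal branch, and choose $q_0$ with $(p_0,q_0)\in\A$.

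Let $\tau$ be defined at some $(p,q)\leq(p_0,q_0)$. Apply Lemma \ref{lem:terms}, and extend $p'$ to decide $\dot b\rs\delta^{p'}$. At least one of the two values of $\tau$ differs from the decided node. So $(p,q)$ has an extension whose first coordinate forces that the value of $\tau$ is not an initial segment of $\dot b$. This property passes to stronger conditions.

Using this observation, Lemma \ref{lem:extend} and the closure of $\A$, choose a decreasing sequence $(p_n,q_n)_{n<\omega}$ such that for all $n$:
\begin{itemize}
\item $\delta^{p_{n+1}}>\delta^{p_n}$, and $\gamma^{p_{n+1}}_k\geq\delta^{p_n}$ for all $k\in\supp(p_n)$;
\item $p_{n+1}$ decides $\dot b\rs\delta^{p_n}$;
\item if $\tau$ is defined at $(p_n,q_n)$, then $p_{n+1}$ forces that the value of $\tau$ at $(p_{n+1},q_{n+1})$ is not an initial segment of $\dot b$.
\end{itemize}
Let $\delta=\sup_n\delta^{p_n}$, and let $z^*\in2^\delta$ be the union of the decided initial segments of $\dot b$. For each term defined at some $(p_n,q_n)$, the union of its values is a limit node different from $z^*$. Let $Z$ be the set of these unions.

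Since each $q_n$ is onto, every node of $\bigcup_nT^{p_n}$ has an extension in $Z$. We have $\gamma_k=\delta$ for every $k$ in the union of the supports. So any node $\ell_k(\bar t,\iota)$ arising in the definition of admissibility comes from a tuple $\bar t$ of members of $Z$. If these members are given by the terms $\tau_0,\dots,\tau_l$, then $\ell_k(\bar t,\iota)$ is given by $\langle k,\iota,\tau_0,\dots,\tau_l\rangle$, and so lies in $Z$. Thus $Z$ is admissible.

By Lemma \ref{lem:limit}, the $p_n$ have a lower bound forcing $T_\delta=Z$. This condition also forces $\dot b\rs\delta=z^*\notin Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Let $G$ be $\PP$-generic. By Lemmas \ref{lem:closed} and \ref{lem:nobranch}, $\kappa$ is inaccessible in $V[G]$, and $T$ is a skew tree of height $\kappa$ with no cofinal branch. By Lemma \ref{lem:extend}, for each $k<\kappa^+$ the union $f_k$ of the maps $f^p_k$, $p\in G$, is an $\varepsilon_k$-embedding defined on all of $T$. Let $v_k$ be the union of the maps $v^p_k$. We take $\rho=f_0$.

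Given an $m$-coloring $F$ in $V[G]$, choose $k>0$ such that $m_k=m$ and $\dot F_k$ is interpreted as $F$. Let $h$ be the level map of $f_k$. For $\beta,\alpha,\sigma,\bar u$ as in the definition of a stabilizing tree, \ref{d4}(ii) and \ref{d3} give
\[F(f_k\sigma,h(\alpha),f_k\bar u)=v_k\big(\sigma,(e_\alpha,\bar u)\big)=v_k\big(\sigma,(e_\alpha,\bar u)\rs\beta\big).\]
Hence $T$ is stabilizing.
\end{proof}

\end{document}
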